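\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\vep}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}

\title{Counting Forms of Large Discriminant with Prime Leading Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count integral binary quadratic forms of discriminant $Dg^2$, with $D$ fixed and not a square, whose leading coefficient is a prime $p\le X$. The error term saves a power of $X$ even when $g$ is an arbitrarily large power of $X$. The main step is a bound for bilinear forms in the roots of a quadratic congruence. It holds for arbitrary coefficients, for variables of any two polynomial sizes, and for frequencies of any polynomial size. For square discriminants the same argument extends the Duke--Friedlander--Iwaniec theorem on Kloosterman fractions to numerators of any polynomial size.
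\end{abstract}

\maketitle

\section{Introduction}

How many integer triples $(a,b,c)$ satisfy $b^2-4ac=h$ when the leading coefficient $a$ is subject to an arithmetic condition? For fixed $h$, with only the sizes of the coefficients restricted, such triples were counted by Oh and Shah \cite{OS} and by Hulse, Kuan, K\i ral and Lim \cite{HKKL}. Here we require $a$ to be a prime, or a product of elements of two arbitrary sets, and we let $h$ be far larger than $a$.

Write $\rho_h(a)$ for the number of $b \bmod 2a$ with $b^2\equiv h \pmod{4a}$. For an interval $I$ we have
\begin{equation}\label{trivial}
\#\{(b,c): b\in I,\ b^2-4ac=h\}=\rho_h(a)\frac{|I|}{2a}+O(\rho_h(a)),
\end{equation}
and the problem is to find cancellation in the error term as $a$ varies. Throughout, $D\equiv 0,1 \pmod 4$ is a fixed integer which is not a square.

\begin{theorem}\label{primetheorem}
For every $\kappa\ge1$ there is $\delta>0$ with the following property. Let $h=Dg^2$ with $1\le g\le X^\kappa$, and let $I_p=(\xi_1p+\lambda_1,\,\xi_2p+\lambda_2]$, where $\xi_1\le\xi_2$ and $-X^\kappa\le\lambda_1\le\lambda_2\le X^\kappa$. Then
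\[
\#\{(p,b,c): p\le X \text{ prime},\ b\in I_p,\ b^2-4pc=h\}
=\sum_{p\le X}\rho_h(p)\frac{|I_p|}{2p}+O_{D,\kappa}(X^{1-\delta}).
\]
\end{theorem}

Since $\sum_{p\le X}\rho_h(p)\sim X/\log X$, the square roots of $h$ modulo $p$ are already equidistributed over the primes $p\le|h|^{\vep}$. The range $X\asymp\sqrt{|h|}$ is that of reduced forms. Without a condition on $a$, their equidistribution is due to Duke \cite{Duke}; see \cite{CU} for growing conductors. We obtain a version for prime $a$.

\begin{cor}\label{dukecor}
Let $D<0$ and $h=Dg^2$. As $g\to\infty$, the number of proper classes of positive definite forms of discriminant $h$ whose minimum is prime is
\[
\Big(\frac{\pi}{3}+o(1)\Big)\frac{\sqrt{|h|}}{\log|h|},
\]
and their CM points become equidistributed on the modular surface.
\end{cor}

The study of roots of quadratic congruences over all moduli begins with Hooley \cite{Hooley}. For prime moduli the basic result is the following.

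\begin{theorem}[Duke--Friedlander--Iwaniec \cite{DFI95}, T\'oth \cite{Toth}]
For a fixed irreducible quadratic $f\in\Z[t]$, the fractions $\nu/p$ with $f(\nu)\equiv0\pmod p$ are equidistributed modulo one.
\end{theorem}

The widest uniformity in the discriminant that we know of in the literature is recent.

\begin{theorem}[Grimmelt--Merikoski \cite{GM}]
Let $1\le n\le X^{1+o(1)}$ be squarefree and $0\le\xi\le1$. Among the fractions $\nu/p\in(0,1]$ with $p\le X$ and $\nu^2+n\equiv0\pmod p$, the number in $(0,\xi]$ is $\xi$ times the total, up to an error $o(\pi(X))$.
\end{theorem}

There the quadratic field varies, whereas in Theorem \ref{primetheorem} the field is fixed and the conductor varies, so neither result contains the other. Reduced forms require a discriminant of size $X^2$. Even when all moduli $a\le X$ are summed, the spectral bounds of \cite{DFI12} go only slightly beyond that size.

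To state our main estimate, let $f(t)=t^2+Bt+C$ have discriminant $D$, with $B\in\{0,1\}$. By a \emph{root} we mean a pair $(a,\nu)$ with $a\ge1$, $(a,D)=1$, $\nu\in\Z/a\Z$ and $f(\nu)\equiv0\pmod a$. We write $m\sim M$ for $M<m\le2M$, and $e(t)=e^{2\pi it}$.

\begin{theorem}\label{bilineartheorem}
For all $\vep>0$ and $\kappa\ge1$ there is $\delta>0$ with the following property. Let $X=MN$ with $M,N\ge X^\vep$, let $k\ne0$ be an integer and $\lambda$ a real number with $|k|,|\lambda|\le X^\kappa$, and let $\alpha,\beta$ be any functions on roots which are bounded by one. Then
\[
\sum_{\substack{m\sim M,\ n\sim N\\ (m,n)=(mn,D)=1}}\ \sum_{\substack{\nu \bmod mn\\ mn\mid f(\nu)}}\alpha(m,\nu)\beta(n,\nu)\,e\Big(\frac{k\nu+\lambda}{mn}\Big)\ll_{D,\vep,\kappa}X^{1-\delta}.
\]
\end{theorem}

\begin{remark}
Even for $k=1$, the bilinear estimates of \cite{DFI95,Toth,GM} need one variable to be smaller than $X^{1/3}$. Taking $\beta=1$ above gives cancellation on average over the level $m$ up to $X^{1-\vep}$, while the linear estimates of those papers and of \cite{Ngo} stop at $X^{1/2}$.
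\end{remark}

When the discriminant is a square, $f$ factors and its roots give rise to Kloosterman fractions $\ol m/n$, where $m\ol m\equiv1\pmod n$. Our method covers this case too.

\begin{theorem}\label{squaretheorem}
With $M,N,k,\lambda$ as in Theorem \ref{bilineartheorem} and $|\alpha_m|,|\beta_n|\le1$, there is $\delta=\delta(\vep,\kappa)>0$ such that
\[
\sum_{\substack{m\sim M,\ n\sim N\\(m,n)=1}}\alpha_m\beta_n\,e\Big(\frac{k\ol m}{n}+\frac{\lambda}{mn}\Big)\ll_{\vep,\kappa}X^{1-\delta}.
\]
\end{theorem}

This should be compared with the following bound.

\begin{theorem}[Duke--Friedlander--Iwaniec \cite{DFI97}]
For $\lambda=0$ the sum above is
$\ll\|\alpha\|_2\|\beta\|_2\,(|k|+MN)^{3/8}(M+N)^{11/48+\vep}$.
\end{theorem}

For $M=N$ this is nontrivial only when $|k|<X^{37/36}$, and the improvement by Bettin and Chandee \cite{BC} only when $|k|<X^{21/20}$; see also \cite{DRZ}. For small $k$ those bounds save much more than ours. Our $\delta$ is very small, and we have not tried to optimize it. Our method also says nothing about large squarefree discriminants.

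The proofs use no automorphic forms. We represent the roots modulo $m$ and $n$ by elements $z$ and $w$ of a quadratic order, and move along the lines $(z+jt,w+t)$. On such a line the phase is a slowly varying function times a periodic one. The period is essentially the norm of $z-j\ol w$ times one coordinate each of $z$ and $w$.

Three obstacles arise. First, the period is much longer than the line. The $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB78} and Graham and Ringrose \cite{GR}, deals with this if the period has only small prime factors. Heath-Brown \cite{HB01} applied it to roots of a cubic congruence by discarding all other lines, which is enough for a lower bound but not for an asymptotic formula. We vary the direction $j$ instead, and show that the lines with smooth period, suitably weighted, cover almost all pairs $(z,w)$ almost evenly. Replacing $1$ by a weight that is close to $1$ in mean square is in the spirit of Jutila's circle method \cite{Jutila}.

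Second, the coefficients must be removed by the Cauchy--Schwarz inequality, which produces four periods at once. We insert the weight beforehand, so that all four are automatically smooth. Third, large $k$ and $\lambda$ make the archimedean part of the phase oscillate. On short segments it is a polynomial of bounded degree, and the same differencing removes it.

Section \ref{weight} constructs the weight, and Sections \ref{param} and \ref{phase} contain the algebra. Theorems \ref{bilineartheorem}, \ref{squaretheorem} and \ref{primetheorem} are proved in Sections \ref{bilinear}, \ref{square} and \ref{primes}. The differencing argument is in the appendix.

\section{The Weight Function $\theta(y)$}\label{weight}

We first fix notation. We assume that $X$ is large and $0<\vep\le1$. Implied constants may depend on $D,\vep,\kappa$. The symbol $\E$ denotes an average and $|y|$ the maximum norm. Put
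\[
P=\lfloor X^{\vep/300}\rfloor,\qquad T=P^{50},\qquad F(x,s)=x^2-Bxs+Cs^2 .
\]
Thus $F(x,s)$ is the norm of $x+s\omega$, where $f(\omega)=0$, and $F$ has no nontrivial integer zero. Call a nonzero integer \emph{smooth} if every prime power dividing it is at most $P^{15}$. Call $s$ \emph{good} if it is smooth and there is a prime $p$ with
\[
P<p\le2P^2,\qquad p\,\|\,s,\qquad p\nmid k.
\]
For each good $s$ we fix one such prime $p(s)$.

We work in dimension $d\in\{1,2\}$, with $F_1(y)=y$ and $F_2=F$. Let
\begin{equation}\label{parameters}
P^{100}\le W\le Z\le P^{O(1)},\qquad 2\le H\le P^{1/2},\qquad J=\lfloor HZ/W\rfloor,
\end{equation}
with $H$ an integer, and put $Y=3HZ$. Choose an integer $r=O(1)$ and $P_1\in[P,P^2]$ with $P_1^r=(Y/P^6)^d$. Consider the primes in $(P_1,2P_1]$ which do not divide $k$ and modulo which $f$ has a zero. There are $\gg P_1/\log P_1$ of them, since only $O(1)$ primes of this size divide $k$. Let $\mc Q$ be the set of products of $r$ distinct such primes. Then $q\asymp(Y/P^6)^d$ for $q\in\mc Q$, and $\sum_{q\in\mc Q}1/q\gg(\log X)^{-r}$.

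For $q\in\mc Q$ fix a zero $\nu_q$ of $f$ modulo $q$, and define a lattice of index $q$ in $\Z^d$ by
\[
\Lambda_q=q\Z\quad(d=1),\qquad \Lambda_q=\{(x,s):x+s\nu_q\equiv0 \bmod q\}\quad(d=2).
\]
We have $q\mid F_d(y)$ on $\Lambda_q$. Hence its nonzero vectors have length $\gg q^{1/d}$, and it has a basis of vectors of length $\ll q^{1/d}$. Set
\[
\theta(y)=\Big(\sum_{q\in\mc Q}\frac1q\Big)^{-1}\#\{q\in\mc Q:y\in\Lambda_q\}\qquad(0<|y|\le Y),
\]
and $\theta(y)=0$ otherwise.

\begin{prop}\label{weightprop}
We have $0\le\theta\le X^{o(1)}$. If $\theta(y)\ne0$, then $y$ is good when $d=1$, and $F(y)$ is smooth when $d=2$. For every nonempty $\mc J\subset\{1,\dots,J\}$,
\begin{equation}\label{meansquare}
\sum_{\substack{z,w\in\Z^d\\|z|\le Z,\ |w|\le W}}\Big|\E_{j\in\mc J}\theta(z-jw)-1\Big|^2\ll(ZW)^d\,\frac{J}{|\mc J|\,H}\,X^{o(1)}.
\end{equation}
\end{prop}

\begin{proof}
For $0<|y|\le Y$ the integer $F_d(y)$ has $O(1)$ prime factors exceeding $P$, which gives the bound on $\theta$. If $\theta(y)\neq0$, then $F_d(y)=qq'$ with $q\in\mc Q$ and $q'\ll P^{12}$, so $F_d(y)$ is smooth. Since $|q'|<q$, some prime factor of $q$ does not divide $q'$. Thus $y$ is good when $d=1$.

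Let $\mc B\subset[-Y,Y]^d$ be a box and $q_0\le P$. A class modulo $q_0$ meets $\Lambda_q$ in a coset of $q_0\Lambda_q$. The number of nonzero points of this coset in $\mc B$ is
\[
\frac{\operatorname{vol}\mc B}{q_0^dq}+O\big(1+(Yq^{-1/d})^{d-1}\big)=\frac1q\Big(\frac{\operatorname{vol}\mc B}{q_0^d}+O(Y^dP^{-6})\Big).
\]
Summing over $q$ gives, for every $y_0$,
\begin{equation}\label{major}
\sum_{y\in\mc B,\ y\equiv y_0\,(q_0)}(\theta(y)-1)\ll Y^dP^{-6}.
\end{equation}

Now cover the range of $w$ by $O(H^d)$ cubes $\mc W$ with $W_1=\lceil W/H\rceil$ integer points on each side, and fix one of them. Note that $JW_1\asymp Z$. For each $j$, the points $z-jw$ with $|z|\le Z$ and $w\in\mc W$ lie in a box $\mc B_j\subset[-Y,Y]^d$ with sides $O(Z)$. Put $\phi_j=(\theta-1)1_{\mc B_j}$ and $K(\xi)=\sum_{w\in\mc W}e(\xi\cdot w)$. We extend the sum over $z$ to $\Z^d$, apply Parseval's identity, and use $2|\hat\phi_j\hat\phi_{j'}|\le|\hat\phi_j|^2+|\hat\phi_{j'}|^2$. This gives
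\begin{equation}\label{parseval}
\sum_{|z|\le Z}\sum_{w\in\mc W}\Big|\sum_{j\in\mc J}\phi_j(z-jw)\Big|^2\le\sum_{j\in\mc J}\int_{[0,1]^d}|\hat\phi_j(\xi)|^2\sum_{|i|\le J}|K(i\xi)|\,d\xi .
\end{equation}

By Dirichlet's theorem, each coordinate of $\xi$ is within $H/(q_1Z)$ of a reduced fraction whose denominator $q_1$ is at most $Z/H$. Suppose that $q_1>H$ for some coordinate $\xi'$. Then the classical estimate
\[
\sum_{|i|\le J}\min(W_1,\|i\xi'\|^{-1})\ll(J/q_1+1)(W_1+q_1\log q_1)
\]
shows that the sum over $i$ in \eqref{parseval} is $\ll JW_1^dH^{-1}\log X$. We also have $\int|\hat\phi_j|^2\ll Z^dX^{o(1)}$.

The remaining $\xi$ form a set of measure $\ll(H^2/Z)^d\le P^2Z^{-d}$. Each is within $H/Z$ of a rational point with denominator $q_0\le H^2\le P$. Splitting into classes modulo $q_0$ and summing by parts, we get from \eqref{major}
\[
\hat\phi_j(\xi)\ll q_0^dH^dY^dP^{-6}\ll H^8Z^dP^{-6}\le Z^dP^{-2}.
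\]
The integral of $|\hat\phi_j|^2$ over this set is therefore $\ll Z^dP^{-2}$, and the sum over $i$ is trivially $\ll JW_1^d$.

Hence \eqref{parseval} is $\ll|\mc J|J(ZW_1)^dH^{-1}X^{o(1)}$. Summing over the cubes and dividing by $|\mc J|^2$ proves \eqref{meansquare}.
\end{proof}

\section{The Parametrization of Roots}\label{param}

We recall the correspondence of Gauss, as used in \cite{Hooley}. A root $(a,\nu)$ gives the form
\[
Q_{a,\nu}(u,s)=\frac{F(au-\nu s,\,s)}{a}=au^2-(2\nu+B)us+\frac{f(\nu)}{a}s^2 .
\]
It has discriminant $D$, is primitive because $(a,D)=1$, and is positive if $D<0$. In each of the finitely many proper classes of such forms, fix a representative $Q$ with $Q(0,1)$ odd. Then $Q_{a,\nu}(u,s)=Q(uv+sv')$ for one $Q$ and some $v,v'\in\Z^2$ with $\det(v,v')=1$. Changing $\nu$ by a multiple of $a$ adds a multiple of $v$ to $v'$, and $v$ is unique up to proper automorphs of $Q$. The roots therefore correspond bijectively to the pairs $(Q,v)$ in which $v=(v_1,v_2)$ is primitive, $a=Q(v)$ is prime to $D$, and $v$ lies in a fixed angular sector $\mc S_Q$ on which $Q(v)\asymp|v|^2$. Each modulus $a\le X^{O(1)}$ has at most $X^{o(1)}$ roots.

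For $j\ge1$ write $(j,1)=uv+sv'$ and $x=au-\nu s$. Then
\begin{equation}\label{dictionary}
s=v_1-jv_2,\qquad F(x,s)=aQ(j,1),\qquad 2x-Bs=\langle v,(j,1)\rangle,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the symmetric bilinear form with $\langle v,v\rangle=2Q(v)$. The last identity comes from differentiating $Q_{a,\nu}$ in $u$. Since $uv_2\equiv1\pmod s$, we also have for $s\ne0$
\begin{equation}\label{hooley}
\frac{\nu}{a}\equiv\frac{\ol{v_2}}{s}-\frac{x}{as}\pmod 1 .
\end{equation}
The freedom to choose $j$ lets us make $s$ good.

\begin{prop}\label{choice}
There is an absolute constant $0<\gamma<1$ with the following property. Let $P^{300}\le M\le X$, and let $V\le P^{1/8}$ be an integer with $\log V\gg\log X$. Apart from $O(MV^{-1}X^{o(1)})$ exceptions, each root $(m,\nu)$ with $m\sim M$ has a primitive vector $z=(x,s)$ such that
\[
x+s\nu\equiv0 \pmod m,\qquad |z|\ll V\sqrt M,\qquad s\text{ is good},\qquad F(z)=m\ell .
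\]
Here $\ell$ belongs to a fixed set of $O(V)$ nonzero integers of size $O(V^2)$ with no prime factor below $V^\gamma$. The pair $(z,\ell)$ determines the root.
\end{prop}

\begin{proof}
Fix $Q$. The polynomial $Q(j,1)$ has at most two zeros modulo each prime, and at most one modulo $2$. By the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}, there is an absolute $\gamma$ such that the set $\mc J$ of $j\le V$ for which $Q(j,1)$ has no prime factor below $V^\gamma$ satisfies $|\mc J|\gg V/\log^2V$.

Apply Proposition \ref{weightprop} with $d=1$, $Z=W\asymp\sqrt M$ and $H=J=V$. It shows that $\E_{j\in\mc J}\theta(v_1-jv_2)\ge1/2$ for all but $O(MV^{-1}X^{o(1)})$ of the vectors $v$ in question. For any given $m$, only $O(V^{1-\gamma})$ of the $j\in\mc J$ have $(Q(j,1),m)>1$, and they contribute $o(1)$ to this average. So we can choose $j\in\mc J$ such that $s=v_1-jv_2$ is good and $\ell=Q(j,1)$ is prime to $m$.

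The bound on $z$ follows from \eqref{dictionary}. A prime dividing $x$ and $s$ would divide $m$, since $(u,s)=1$, and hence also $\ell=Q_{m,\nu}(u,s)$. Thus $z$ is primitive. It follows that $(s,m)=1$, so $m=F(z)/\ell$ and $\nu\equiv-x\ol s\pmod m$ are determined.
\end{proof}

\section{The Phase Along a Line}\label{phase}

Fix nonzero integers $\ell,\ell'$ and a direction $j\ge1$. For $z=(x,s)$ and $w=(x',s')$ put
\[
r=xx'-Css',\qquad \sigma=xs'+x's-Bss',
\]
so that $(x+s\omega)(x'+s'\omega)=r+\sigma\omega$. With $\ol w=(x'-Bs',-s')$, define
\begin{gather*}
y=(y_1,y_2)=z-j\ol w,\qquad R=ss'F(y),\\
\tau=sy_1+jy_2x',\qquad U=\tau r+y_2^2(C\sigma-Br).
\end{gather*}
The vector $y$, and hence $R$, is constant on the line
\begin{equation}\label{line}
(x,x')\longmapsto(x+jt,\ x'+t),\qquad t\in\Z .
\end{equation}
From $y_2x=sy_1+j\sigma$ and $y_2x'=\sigma-s'y_1+Bs'y_2$ we obtain the identity
\begin{equation}\label{bezout}
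R=\tau\sigma-y_2^2r .
\end{equation}

Suppose now that $z$ and $w$ are primitive, that $F(z)=m\ell$ and $F(w)=n\ell'$ are coprime, and that $(mn,\nu)$ is a root with $m\mid x+s\nu$ and $n\mid x'+s'\nu$. We call such a pair $(z,w)$ \emph{admissible}. Then $(r,\sigma)=1$, because modulo any prime one of $x+s\omega$ and $x'+s'\omega$ is invertible and the other is nonzero. Moreover
\[
i_1=\frac{r+\sigma\nu}{mn}\qquad\text{and}\qquad i_2=\frac{r\nu+Br-C\sigma}{mn}=(\nu+B)i_1-\sigma\frac{f(\nu)}{mn}
\]
are integers, and $ri_1-\sigma i_2=F(r,\sigma)/(mn)=\ell\ell'$. Put $I=\tau i_1-y_2^2i_2$. Using \eqref{bezout}, we find
\begin{equation}\label{three}
R\nu=mnI-U,\qquad \sigma I=y_2^2\ell\ell'+Ri_1,\qquad rI=\tau\ell\ell'+Ri_2 .
\end{equation}
The last two relations determine $I$ modulo $R$.

This leads to a definition that makes sense for all $(z,w)$ with $R\ne0$, admissible or not. For $p^e\,\|\,R$ define $I_p$ modulo $p^e$ to be $y_2^2\ell\ell'\ol\sigma$ if $p\nmid\sigma$, to be $\tau\ell\ell'\ol r$ if $p\mid\sigma$ and $p\nmid r$, and to be $0$ otherwise. Set
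\begin{equation}\label{kernel}
K_j(z,w)=e\Big(\frac{(\lambda-kU/R)\,\ell\ell'}{F(z)F(w)}\Big)\prod_{p^e\|R}e\Big(\frac{kI_p\ol{(R/p^e)}}{p^e}\Big).
\end{equation}

\begin{prop}\label{phaseprop}
For an admissible pair with $R\neq0$ we have $K_j(z,w)=e((k\nu+\lambda)/(mn))$. On any line \eqref{line} with $R\ne0$, the factor of \eqref{kernel} at $p^e$ has period $p^e$ in $t$. If $p\,\|\,s$ and $p\nmid xs'F(y)$, the factor at $p$ is
\[
e\Big(\frac{A_0\,\ol{xF(y)}}{p}\Big),\qquad A_0=kj^2\ell\ell'\,\ol{(s/p)} .
\]
\end{prop}

\begin{proof}
The first claim follows from \eqref{three} and the Chinese remainder theorem. The second holds because $r,\sigma,\tau$ are integer polynomials in $t$. For the third, note that $p\,\|\,R$, and that $\sigma\equiv xs'$ and $y_2\equiv js'$ modulo $p$.
\end{proof}

\section{The Bilinear Form}\label{bilinear}

By symmetry we assume $M\ge N$, so that $M\ge N\ge P^{300}$. Let $1\le V\le P^{1/8}$ and $0<|\ell|,|\ell'|\ll V^2$. With a sufficiently large constant $C_1\ge1$, put
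\[
Z=C_1V\sqrt M,\qquad W=C_1V\sqrt N,\qquad H=\lfloor P^{1/2}\rfloor,
\]
and take $J$ and $\theta$ from Section \ref{weight} with $d=2$. Note that $W\ge P^{150}$. Let
\begin{align*}
\mc Z&=\{z=(x,s):\ |z|\le Z,\ s\text{ good},\ F(z)/\ell\sim M\},\\
\mc W&=\{w=(x',s'):\ |w|,|\ol w|\le W,\ s'\text{ good},\ F(w)/\ell'\sim N\}.
\end{align*}
Let $\mc K_j$ be the $\mc Z\times\mc W$ matrix with entries $\theta(z-j\ol w)K_j(z,w)$, taken to be zero where $\theta$ vanishes.

\begin{prop}\label{normprop}
There is $0<\delta_1\le1/16$, independent of $V$, such that for all $j\le J$ the operator norm satisfies
\[
\|\mc K_j\|\ll ZWP^{-\delta_1}X^{o(1)}.
\]
\end{prop}

\begin{proof}
We suppress factors $X^{o(1)}$. Let $\mc K^{s,s'}$ be the block with given $s$ and $s'$, so that
\begin{equation}\label{blocks}
\|\mc K_j\|^2\le\sum_{s,s'}\|\mc K^{s,s'}\|^2 .
\end{equation}
Trivially $\|\mc K^{s,s'}\|^2\ll ZW$. Write $p=p(s)$. Only $O(1)$ primes exceeding $P$ divide $j$, so there are $O(ZW/P)$ pairs $(s,s')$ with $p\mid js'$. We use the trivial bound for these. Fix any other pair. Then $p\nmid A_0$, since $|\ell|,|\ell'|<P$.

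The fourth power of the norm of a matrix $\mc K$ is at most the trace of $(\mc K\mc K^*)^2$. Hence
\begin{equation}\label{cycle}
\|\mc K^{s,s'}\|^4\le\sum_{x_1,x_2,x_1',x_2'}\Theta\cdot K_{11}\ol{K_{12}}\,\ol{K_{21}}K_{22}.
\end{equation}
Here $K_{ii'}$, $y_{ii'}$ and $R_{ii'}$ are the values of $K_j$, $y$ and $R$ at $z=(x_i,s)$ and $w=(x'_{i'},s')$, and $\Theta=\prod_{i,i'}\theta(y_{ii'})$. Each variable runs over $O(1)$ intervals, and the summand is defined for all integer quadruples.

Shift the quadruple by $(jt,jt,t,t)$ and average over $1\le t\le T$. This leaves $\Theta$ unchanged, and it alters the sum by
\[
\ll Z^2W^2(JT/Z+T/W)\ll Z^2W^2/P .
\]
Next discard the quadruples for which
\[
p\mid(x_1-x_2)\big(F(y_{11})-F(y_{12})\big)\prod_{i,i'}F(y_{ii'}) .
\]
Each factor is a polynomial of degree one or two in one of the four variables, with leading coefficient $\pm1$ or $\pm j^2$. So there are $O(Z^2W^2/P)$ such quadruples.

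For a remaining quadruple with $\Theta\ne0$, we check that the function of $t$ satisfies the hypotheses of Proposition \ref{vdc}.

(a) By Proposition \ref{phaseprop}, the four factors at $p$ combine, away from two classes of $t$, to
\[
e\Big(\frac{A_1\ol{(x_1+jt)}+A_2\ol{(x_2+jt)}}{p}\Big),\qquad A_1=A_0\big(\ol{F(y_{11})}-\ol{F(y_{12})}\big).
\]
Here $p\nmid jA_1(x_1-x_2)$, so this has the required shape.

(b) Each $R_{ii'}=ss'F(y_{ii'})$ is a product of three smooth numbers, so its prime power divisors are at most $P^{45}$. Start from the prime power factorization of $R_{ii'}/p$, and merge two factors whenever their product is at most $P^{45}$. In the end all factors but one exceed $P^{22}$, so there are $O(1)$ of them. The rest of the product in \eqref{kernel} thus splits into $O(1)$ functions whose periods are at most $P^{45}$ and prime to $p$.

(c) For complex $|t|\le T^2$ we have
\[
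F(x_i+jt,s)-F(x_i,s)\ll ZJT^2\ll Z^2P^{-49},
\]
while $|F(x_i,s)|>M\gg Z^2/P$. The same holds for $w$, with $W$ in place of $Z$. So the argument of the first exponential in \eqref{kernel} is holomorphic and of size at most $P^{O(1)}$ on this disc.

The average over $t$ is therefore $O(P^{-\delta_0})$, where $0<\delta_0\le1/4$ does not depend on $V$. So \eqref{cycle} is $\ll Z^2W^2P^{-\delta_0}$, and \eqref{blocks} gives the result with $\delta_1=\delta_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilineartheorem}]
Take $V=\lfloor P^{\delta_1/8}\rfloor$ and $V_1=\lfloor V^{\gamma/3}\rfloor$. Apply Proposition \ref{choice} with parameter $V_1$ to the roots modulo $m$, obtaining $(z,\ell)$, and with parameter $V$ to the roots modulo $n$, obtaining $(w,\ell')$. Since $|\ell|\ll V_1^2$ and all prime factors of $\ell'$ are at least $V^\gamma$, we have $(\ell,\ell')=1$.

The exceptional roots contribute $O(X^{1+o(1)}/V_1)$. For each root modulo $m$ there are $O(NV_1^{-\gamma})$ values of $n$ with $(n,\ell)>1$, and similarly with the roles reversed. At a cost of $O(X^{1+o(1)}V_1^{-\gamma})$ we may thus assume that $(n,\ell)=(m,\ell')=1$.

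Fix one of the $O(V^2)$ pairs $(\ell,\ell')$. Its contribution has the form
\[
\Sigma=\sum_{z\in\mc Z}\sum_{w\in\mc W}\alpha(z)\beta(w)\,1_{(m,n)=1}\,e\Big(\frac{k\nu+\lambda}{mn}\Big),
\]
where $\alpha$ and $\beta$ are supported on the chosen vectors. We have $\|\alpha\|_2\|\beta\|_2\ll X^{1/2+o(1)}$, and every pair that contributes is admissible.

Insert the factor $\E_{j\le J}\theta(z-j\ol w)$. By \eqref{meansquare} and the Cauchy--Schwarz inequality, this changes $\Sigma$ by $O(X^{1/2+o(1)}ZWH^{-1/2})$. For each $j$, Proposition \ref{phaseprop} lets us replace the exponential by $K_j(z,w)$. We then remove the condition $(m,n)=1$ by M\"obius inversion, and the sum for this $j$ is at most
\[
\|\mc K_j\|\sum_{q\ge1}\|\alpha1_{q\mid m}\|_2\,\|\beta1_{q\mid n}\|_2\ll\|\mc K_j\|\,X^{1/2+o(1)}
\]
by the divisor bound. As $ZW\ll V^2X^{1/2}$, Proposition \ref{normprop} gives $\Sigma\ll V^2P^{-\delta_1}X^{1+o(1)}$. The whole bilinear form is therefore
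\[
\ll X^{1+o(1)}\big(V^4P^{-\delta_1}+V_1^{-\gamma}\big)\ll X^{1-\delta}. \qedhere
\]
\end{proof}

\section{Square Discriminants}\label{square}

The proof of Theorem \ref{squaretheorem} is the one-dimensional version of the same argument. The reciprocity law $\ol m/n+\ol n/m\equiv1/(mn)\pmod 1$ allows us to assume $M\ge N$, after increasing $\kappa$. Take $\theta$ and $J$ from Section \ref{weight} with $d=1$, $Z=2M$, $W=2N$ and $H=\lfloor P^{1/2}\rfloor$. Inserting $\E_{j\le J}\theta(m-jn)$ changes the sum by $O(X^{1+o(1)}H^{-1/2})$.

Fix $j$ and put $y=m-jn$. For $y\ne0$, reciprocity gives
\begin{equation}\label{squarekernel}
1_{(m,n)=1}\,e\Big(\frac{k\ol m}{n}+\frac{\lambda}{mn}\Big)=1_{(n,y)=1}\,e\Big(-\frac{k\ol n}{y}\Big)\,e\Big(\frac{k}{ny}+\frac{\lambda}{mn}\Big).
\end{equation}
Consider the matrix whose entries are $\theta(y)$ times \eqref{squarekernel}. As in \eqref{cycle}, the fourth power of its norm is bounded by a sum over $(m_1,m_2,n_1,n_2)$ in which all four numbers $y_{ii'}=m_i-jn_{i'}$ are good. We shift by $(jt,jt,t,t)$ and average over $t\le T$, at a cost of $O(X^{2+o(1)}/P)$.

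Let $p=p(y_{11})$. There are $O(X^2/P)$ quadruples with $p\mid j$, because $y_{11}$ must then be divisible by one of $O(1)$ primes in $(P,2P^2]$. If $p\nmid j$, then for given $m_1$ and $n_1$ the condition $p\mid y_{12}y_{21}y_{22}$ holds for $O(X/P)$ pairs $(m_2,n_2)$. We discard all these quadruples.

For the others, split the periodic part of \eqref{squarekernel} by the Chinese remainder theorem. The only factor at $p$ is $e(A_1\ol{(n_1+t)}/p)$, with $p\nmid A_1$. This gives hypothesis (a) of Proposition \ref{vdc} with $A_2=0$. Hypothesis (b) holds as before because the $y_{ii'}$ are smooth, and (c) holds because $JT^2=o(M)$ and $T^2=o(N)$. The norm of the matrix is thus $\ll X^{1/2+o(1)}P^{-\delta_0/4}$. Since $\|\alpha\|_2\|\beta\|_2\ll X^{1/2}$, Theorem \ref{squaretheorem} follows. \qed

\section{Sums over Primes}\label{primes}

Put $S(a)=\sum_\nu e((k\nu+\lambda)/a)$, summed over the roots $(a,\nu)$. In particular $S(a)=0$ unless $(a,D)=1$. Since Theorem \ref{bilineartheorem} covers every range, we need linear sums only of very small level, but we need them for large $k$.

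\begin{prop}\label{linear}
For every $\kappa\ge1$ there is $\delta_2>0$ such that
\[
\sum_{a\le X',\ q\mid a}S(a)\ll X^{1-\delta_2}
\]
whenever $X'\le X$, $q\le X^{\delta_2}$, $k\ne0$ and $|k|,|\lambda|\le X^\kappa$.
\end{prop}

\begin{proof}
We discard $a\le X^{1/2}$, split the rest dyadically and double $\kappa$. It then suffices to treat a range $X<a\le X'$ with $X'\le2X$. Take $\vep=1$ in the definition of $P$, and suppose that $q|D|\le P$.

By Section \ref{param}, we must sum for each $Q$ over the primitive $v$ in
\[
\Omega=\{v\in\mc S_Q:X<Q(v)\le X'\}
\]
with $q\mid Q(v)$ and $(Q(v),D)=1$. We have $\Omega\subset[-Z,Z]^2$ with $Z\asymp\sqrt X$, and every line meets $\Omega$ in $O(1)$ intervals. Use Proposition \ref{weightprop} with $d=1$, $W=Z$ and $H=J=\lfloor P^{1/2}\rfloor$ to insert $\E_{j\le J}\theta(v_1-jv_2)$, at a cost of $O(X^{1+o(1)}H^{-1/2})$.

Fix $j$ and write $v=(s+jt,t)$, where $s$ is good and $s\ll HZ$. By \eqref{hooley}, the summand is $\theta(s)$ times
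\[
\chi(t)\,1_{(t,s)=1}\,e\Big(\frac{k\ol t}{s}\Big)\,e\Big(\frac{\lambda-kx/s}{Q(s+jt,t)}\Big).
\]
Here $\chi$ is the indicator of the conditions on $Q(v)$ and has period $q|D|$, while $x$ is linear in $t$ by \eqref{dictionary}. Cut the range of $t$ into segments of $T$ consecutive integers. This leaves $O(HZT)\ll X/P$ points in all.

Proposition \ref{vdc} applies on each segment with $p=p(s)$. Hypothesis (a) holds with $A_2=0$ because $p\nmid k$. Hypothesis (b) holds because $s$ is smooth and $q|D|<p$. Hypothesis (c) holds because $Q(s+jt,t)$ changes by $O(HZT^2)=o(X)$ when $t$ moves by at most $T^2$ in $\mathbb C$. The sum is therefore $\ll X^{1+o(1)}(P^{-\delta_0}+H^{-1/2})$.
\end{proof}

\begin{prop}\label{primeweyl}
For every $\kappa\ge1$ there is $\delta>0$ such that $\sum_{p\le X}S(p)\ll X^{1-\delta}$ whenever $k\ne0$ and $|k|,|\lambda|\le X^\kappa$.
\end{prop}

\begin{proof}
By partial summation it suffices to bound $\sum_{a\le X'}\Lambda(a)\mu^2(a)S(a)$ for $X'\le X$. We apply Vaughan's identity \cite[Chapter 13]{IK} with both parameters equal to $L=X^{\delta_2/8}$. Up to powers of $\log X$ and an error $O(L)$, we must bound
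\[
\sum_{q\le L^2}\max_{X''\le X}\Big|\sum_{a\le X'',\ q\mid a}\mu^2(a)S(a)\Big|\qquad\text{and}\qquad\sum_{\substack{m,n>L\\ mn\le X'}}\alpha_m\beta_n\,\mu^2(mn)S(mn),
\]
where $\alpha_m,\beta_n\ll X^{o(1)}$.

In the first sum write $\mu^2(a)=\sum_{r^2\mid a}\mu(r)$. The terms $r>L^3$ contribute $O(X^{1+o(1)}/L)$ trivially. The terms $r\le L^3$ contribute $O(L^5X^{1-\delta_2})$ by Proposition \ref{linear}.

In the second sum, $\mu^2(mn)=\mu^2(m)\mu^2(n)1_{(m,n)=1}$. We split $m$ and $n$ dyadically and remove the condition $mn\le X'$ by Perron's formula. Each piece has $M,N\ge L$ and $MN\le X$, so Theorem \ref{bilineartheorem} applies with $\delta_2/8$ and $4\kappa/\delta_2$ in place of $\vep$ and $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primetheorem}]
By \eqref{trivial}, the primes dividing $2h$ contribute $O(\log X)$ to the error term. For any other $p$, the solutions of $b^2\equiv h\pmod{4p}$ are $b\equiv g(2\nu+B)\pmod{2p}$, where $(p,\nu)$ is a root. The number of $b\in I_p$ in such a class is
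\[
\frac{|I_p|}{2p}+\{t_1\}-\{t_2\},\qquad t_i=\frac{\xi_i}{2}+\frac{-g\nu+(\lambda_i-gB)/2}{p},
\]
where $\{\cdot\}$ is the fractional part. The inequalities of Erd\H os--Tur\'an and Koksma give
\[
\sum_{p,\nu}\big(\{t_i\}-\tfrac12\big)\ll1+\sum_{1\le n\le X}\frac1n\Big|\sum_{p,\nu}e(nt_i)\Big| .
\]
The inner sums are bounded by Proposition \ref{primeweyl}, with $k=-ng$, $\lambda=n(\lambda_i-gB)/2$ and $\kappa+1$ in place of $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dukecor}]
The form $(p,b,c)$ has the CM point $(-b+\sqrt h)/(2p)$. Fix a region $[x_1,x_2)\times[y,\infty)$ in the upper half plane, and apply Theorem \ref{primetheorem} with $X=\sqrt{|h|}/(2y)$. The number of such points in the region is
\[
\Big(\frac{x_2-x_1}{y}+o(1)\Big)\frac{\sqrt{|h|}}{\log|h|},
\]
and $(x_2-x_1)/y$ is its hyperbolic area. By approximation the same holds for every subset of the standard fundamental domain with boundary of measure zero. That domain has area $\pi/3$, and the minimum of a reduced form is its leading coefficient.
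\end{proof}

\appendix
\section{}

We prove the form of the $q$-van der Corput estimate used above; compare \cite{GR,HB01}. We use Weil's bound in the following form \cite[Theorem 2]{MM}: if $\mc R$ is a nonconstant rational function over $\mathbb F_p$ of bounded degree and $p$ is large, then $\sum_te(\mc R(t)/p)\ll\sqrt p$, where the sum omits the poles.

\begin{prop}\label{vdc}
Let $n\ge1$, let $P$ be a large integer, $T=P^{50}$, and let $p\in(P,2P^2]$ be prime. Let $G_0,\dots,G_n$ be functions on $\Z$ bounded by one, and suppose that:
\begin{itemize}
\item[(a)] $G_0$ has period $p$ and equals $e\big((A_1\ol{(t+c_1)}+A_2\ol{(t+c_2)})/p\big)$ whenever both inverses exist, where $p\nmid A_1(c_1-c_2)$;
\item[(b)] for $i\ge1$, $G_i$ has a period $q_i\le P^{45}$ with $p\nmid q_i$;
\item[(c)] $\psi$ is holomorphic and bounded by $P^n$ on $|t|\le T^2$, and is real for real $t$.
\end{itemize}
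Then, with $\delta_0=2^{-n-1}$,
\[
\E_{1\le t\le T}G_0(t)G_1(t)\cdots G_n(t)\,e(\psi(t))\ll_nP^{-\delta_0}.
\]
\end{prop}

\begin{proof}
By Cauchy's estimates, on $[1,T]$ the function $\psi$ differs from its Taylor polynomial of degree $n$ by at most $2P^nT^{-n-1}\le2/T$. So we may assume that $\psi$ is this polynomial.

Let $\Phi$ and $\Psi$ be bounded by one, and let $\Psi$ have period $q\le P^{45}$. Then
\[
\E_t\Psi(t)\Phi(t)=\E_t\Psi(t)\E_{1\le u\le p}\Phi(t+qu)+O(P^{-3}).
\]
The Cauchy--Schwarz inequality and another shift of $t$ give
\[
\Big|\E_t\Psi(t)\Phi(t)\Big|^2\ll\E_{1\le u,u'\le p}\Big|\E_t\Delta_{q(u-u')}\Phi(t)\Big|+P^{-3},
\]
where $\Delta_v\Phi(t)=\Phi(t+v)\ol{\Phi(t)}$. Differencing preserves periods and lowers the degree of $\psi$. Applying this inequality with $q=q_1,\dots,q_n$ in turn therefore removes $G_1,\dots,G_n$ and $e(\psi)$. Each shift $q_i(u-u')$ is uniformly distributed modulo $p$. So the $2^n$-th power of the absolute value of our average is
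\[
\ll_n\E_{v_1,\dots,v_n \bmod p}\Big|\E_t\Delta_{v_1}\cdots\Delta_{v_n}G_0(t)\Big|+P^{-3}.
\]

For all but a proportion $O_n(1/p)$ of the $(v_1,\dots,v_n)$, the $2^{n+1}$ residues $c_i+\sum_{l\in\mc L}v_l$, with $i\in\{1,2\}$ and $\mc L\subset\{1,\dots,n\}$, are distinct. Outside $O_n(1)$ classes of $t$ the differenced function is then $e(\mc R(t)/p)$, where $\mc R$ has degree at most $2^{n+1}$ and a simple pole at $-c_1$. By Weil's bound its average over $t\le T$ is $O_n(p^{-1/2}+p/T)$. This proves the proposition.
\end{proof}

\begin{thebibliography}{HKKL16}

\bibitem[BC18]{BC} S.~Bettin and V.~Chandee, Trilinear forms with Kloosterman fractions, \emph{Adv. Math.} 328 (2018), 1234--1262.

\bibitem[CU04]{CU} L.~Clozel and E.~Ullmo, \'Equidistribution des points de Hecke, in \emph{Contributions to automorphic forms, geometry, and number theory}, Johns Hopkins Univ. Press, 2004, 193--254.

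\bibitem[DFI95]{DFI95} W.~Duke, J.~Friedlander and H.~Iwaniec, Equidistribution of roots of a quadratic congruence to prime moduli, \emph{Ann. of Math.} 141 (1995), 423--441.

\bibitem[DFI97]{DFI97} W.~Duke, J.~Friedlander and H.~Iwaniec, Bilinear forms with Kloosterman fractions, \emph{Invent. Math.} 128 (1997), 23--43.

\bibitem[DFI12]{DFI12} W.~Duke, J.~Friedlander and H.~Iwaniec, Weyl sums for quadratic roots, \emph{Int. Math. Res. Not.} (2012), 2493--2549.

\bibitem[DRZ26]{DRZ} A.~Dong, N.~Robles and D.~Zeindler, Bilinear forms with Kloosterman fractions and applications, arXiv:2601.00292.

\bibitem[Duk88]{Duke} W.~Duke, Hyperbolic distribution problems and half-integral weight Maass forms, \emph{Invent. Math.} 92 (1988), 73--90.

\bibitem[GM25]{GM} L.~Grimmelt and J.~Merikoski, On the greatest prime factor and uniform equidistribution of quadratic polynomials, arXiv:2505.00493.

\bibitem[GR90]{GR} S.~W.~Graham and C.~J.~Ringrose, Lower bounds for least quadratic nonresidues, in \emph{Analytic number theory}, Progr. Math. 85, Birkh\"auser, 1990, 269--309.

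\bibitem[HB78]{HB78} D.~R.~Heath-Brown, Hybrid bounds for Dirichlet $L$-functions, \emph{Invent. Math.} 47 (1978), 149--170.

\bibitem[HB01]{HB01} D.~R.~Heath-Brown, The largest prime factor of $X^3+2$, \emph{Proc. London Math. Soc.} 82 (2001), 554--596.

\bibitem[HKKL16]{HKKL} T.~A.~Hulse, C.~I.~Kuan, E.~M.~K\i ral and L.-M.~Lim, Counting square discriminants, \emph{J. Number Theory} 162 (2016), 255--274.

\bibitem[Hoo63]{Hooley} C.~Hooley, On the number of divisors of quadratic polynomials, \emph{Acta Math.} 110 (1963), 97--114.

\bibitem[HR74]{HR} H.~Halberstam and H.-E.~Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Jut92]{Jutila} M.~Jutila, Transformations of exponential sums, in \emph{Proceedings of the Amalfi Conference on Analytic Number Theory}, Univ. Salerno, 1992, 263--270.

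\bibitem[MM91]{MM} C.~J.~Moreno and O.~Moreno, Exponential sums and Goppa codes I, \emph{Proc. Amer. Math. Soc.} 111 (1991), 523--531.

\bibitem[Ngo21]{Ngo} H.~T.~Ngo, On roots of quadratic congruences, arXiv:2107.13301.

\bibitem[OS14]{OS} H.~Oh and N.~Shah, Limits of translates of divergent geodesics and integral points on one-sheeted hyperboloids, \emph{Israel J. Math.} 199 (2014), 915--931.

\bibitem[T\'ot00]{Toth} \'A.~T\'oth, Roots of quadratic congruences, \emph{Int. Math. Res. Not.} (2000), 719--739.

\end{thebibliography}

\end{document}
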